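# The localization exponent of critical Erdős–Rényi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the localization exponent of every eigenvector in the semilocalized phase of the Erdős–Rényi graph $\mathbb G(N,d/N)$ with $d\sim b\log N$. If the density of states at an eigenvalue outside $[-2,2]$ is $N^{\rho+o(1)}$, then the normalized eigenvector satisfies $\|\mathbf w\|_\infty^2=N^{-[2\rho-1]_++o(1)}$. In particular, there is a phase of fractal eigenvectors, as predicted by Tarzia. For $\rho<1/2$, almost all eigenvectors are localized around a single vertex. This holds for all of them if $\rho<1/4$, and fails for some if $\rho>1/4$. The threshold $1/4$ was predicted by Alt, Ducatez and Knowles, who proved localization for $\rho<1/24$.

## 1. Introduction

### 1.1. Overview

Let $A$ be the adjacency matrix of $\mathbb G(N,d/N)$ and put $H=A/\sqrt d$. The number of vertices that carry a normalized eigenvector $\mathbf w$ of $H$ is measured by its *localization exponent* $\gamma(\mathbf w)\in[0,1]$, defined by $\|\mathbf w\|_\infty^2=N^{-\gamma(\mathbf w)}$. We work in the critical regime
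$$\frac d{\log N}\to b\in(0,b_*),\qquad b_*=\frac1{2\log2-1}.$$

Let $D_x$ be the degree of $x$ and $\alpha_x=D_x/d$. A vertex with $\alpha_x>2$ creates two eigenvalues near $\pm\Lambda(\alpha_x)$, where $\Lambda(\alpha)=\alpha/\sqrt{\alpha-1}$ [2, 18]. For $|\lambda|>2$ let $\alpha(\lambda)>2$ solve $\Lambda(\alpha)=|\lambda|$, and set
$$h(\alpha)=\alpha\log\alpha-\alpha+1,\qquad \rho(\lambda)=[1-b\,h(\alpha(\lambda))]_+,\qquad \gamma_*(\lambda)=[2\rho(\lambda)-1]_+ .$$
The density of states at $\lambda$ is $N^{\rho(\lambda)+o(1)}$.

Alt, Ducatez and Knowles [1] proved that $\gamma(\mathbf w)=1-o(1)$ in $(-2,0)\cup(0,2)$. Outside $[-2,2]$ they proved *semilocalization*: $\mathbf w$ is close to a combination of profiles around vertices of large degree, whence $\gamma(\mathbf w)\le\rho(\lambda)+o(1)$. They later proved localization around one vertex at the spectral edge [3] and for $\rho<1/24$ [4], and argued in [4] that the right threshold is $1/4$. On heuristic and numerical grounds, Tarzia [17] predicted that $\gamma=\gamma_*$. To our knowledge, no positive lower bound on $\gamma$ was known anywhere in the semilocalized phase.

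We prove both predictions. The resulting phase diagram is the following.

| Region | $\gamma(\mathbf w)$ | Eigenvectors |
|---|---|---|
| $\rho>1/2$ | $2\rho-1+o(1)$ | all are fractal |
| $1/4<\rho<1/2$ | $o(1)$ | almost all, but not all, are localized at one vertex |
| $\rho<1/4$ | $o(1)$ | all are localized at one vertex |

The first region is nonempty exactly when $b<b_*/2$.

Fractal eigenvectors are known rigorously for Rosenzweig–Porter models [16, 12], which consist of a diagonal matrix and an independent mean-field coupling. Here the energies and the couplings are functions of the same discrete graph, and the couplings are heavy-tailed. The mechanism is related to resonant delocalization on trees [7]. Recent work on sparse graphs includes bulk universality [9] and semilocalization for inhomogeneous graphs [10]. The preprint [5] concerns quantum dynamics on $\mathbb G(N,d/N)$; its text was not available to us.

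Unlike [1, 4], we do not treat $d\ll\log N$, and we stay at a fixed distance from $\pm2$. We do not study local eigenvalue statistics.

*Conventions.* Eigenvectors are real and normalized. The constants $C,c>0$ may depend on all fixed parameters. An event has *high probability* if its probability tends to one. It has *very high probability* if, for every fixed $\nu$, its probability is at least $1-N^{-\nu}$ for large $N$.

### 1.2. Results – the localization exponent

Fix a small $\kappa>0$ and put $\mathcal E=\{E\in\mathbb R:2+\kappa\le|E|\le1/\kappa\}$. For small $\kappa$, with high probability the only eigenvalue beyond $\pm1/\kappa$ is the Perron–Frobenius eigenvalue [1, Theorem 1.7].

Let $\mathcal V=\{x:\alpha_x\ge\alpha(2+\kappa/4)\}$. For $x\in\mathcal V$ let $\mathbf v_\pm(x)$ be the localization profiles of [1, Definition 3.2]. They are orthonormal and decay exponentially around $x$; see Proposition 2.1. We write $\mathbf v(x)$ for the profile whose sign is that of the energy under consideration.

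**Theorem 1.1 (Localization exponent).** *Fix $\varepsilon>0$ and $p\in(0,\infty)$. With very high probability, every eigenvector $\mathbf w$ of $H$ with eigenvalue $\lambda\in\mathcal E$ has the following properties.*

1. *$|\gamma(\mathbf w)-\gamma_*(\lambda)|\le\varepsilon$.*
2. *There is $\mathcal R\subset\mathcal V$ with $|\mathcal R|\le N^{\gamma_*(\lambda)+\varepsilon}$ and $\sum_{x\in\mathcal R}\langle\mathbf w,\mathbf v(x)\rangle^2=1-o(1)$.*
3. *$\sum_x|w_x|^p$ equals $N^{(1-p/2)\gamma_*(\lambda)+O(\varepsilon)}$ if $p\ge2$, and $N^{1-p/2+O(\varepsilon)}$ if $p<2$.*

The proof also controls the density of states almost down to the eigenvalue spacing.

**Theorem 1.2 (Density of states).** *Fix $\varepsilon>0$. Let $E\in\mathcal E$ and $N^{-\rho(E)+\varepsilon}\le\eta\le N^{-\varepsilon}$. With very high probability, the number of eigenvalues in $[E-\eta,E+\eta]$ lies between $\eta N^{\rho(E)-\varepsilon}$ and $\eta N^{\rho(E)+\varepsilon}$.*

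### 1.3. Results – localization around a single vertex

Let $B_r(x)$ be the ball of radius $r$ around $x$. We call $\mathbf w$ *localized* if, for some $x\in\mathcal V$,
$$\langle\mathbf w,\mathbf v(x)\rangle^2=1-o(1),\qquad \|\mathbf w|_{B_r(x)^c}\|\le Ce^{-cr}\quad\text{for }0\le r\le\frac{\log N}{\log d}.$$

**Theorem 1.3 (Localization and hybridization).** *Fix $\varepsilon>0$ and a positive $E_0\in\mathcal E$ with $\rho_0:=\rho(E_0)<1/2$. The following holds with high probability.*

1. *With at most $N^{2\rho_0-1/2+\varepsilon}$ exceptions, the eigenvalues with $E_0\le|\lambda|\le1/\kappa$ are simple and have localized eigenvectors. In particular, there are no exceptions if $\rho_0<1/4$.*
2. *If $\rho_0>1/4$, there are an eigenvector $\mathbf w$ with eigenvalue $E_0+o(1)$ and a vertex $x\in\mathcal V$ such that $c\le\langle\mathbf w,\mathbf v(x)\rangle^2\le1-c$.*

For $\rho_0>0$ the range in part 1 contains $N^{\rho_0+o(1)}$ eigenvalues, so the exceptions form a vanishing fraction.

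## 2. Basic definitions and overview of proofs

### 2.1. Basic definitions

We write $X\prec Y$ if $X\le N^\epsilon Y$ with very high probability for every fixed $\epsilon>0$. All estimates are uniform in the vertices and the spectral parameter, and we take union bounds over polynomially many values without comment.

Put $c_*=b/b_*$ and fix $\tau\in(0,c_*/100)$, which can be taken arbitrarily small. Then fix $\delta\in(0,\kappa/8)$ such that $\rho(|E|-2\delta)\le\rho(E)+\tau$ on $\mathcal E$.

Throughout, $z=E+i\eta$ with $E\in\mathcal E$ and $N^{-1}\le\eta\le1$, and
$$G=(H-z)^{-1},\qquad \Gamma=\frac1N\operatorname{Im}\operatorname{Tr}G,\qquad \theta_x=\frac{\operatorname{Im}G_{xx}}{|G_{xx}|}\le1 .$$
A superscript $(T)$ means that the vertices of $T$ have been deleted. We pad $G^{(T)}$ with zeros to an $N\times N$ matrix. Schur's formula and the Ward identity read
$$G_{xx}=\frac{-1}{z+\Sigma_x},\quad \Sigma_x=\frac1d\sum_{a,a'\sim x}G^{(x)}_{aa'},\qquad \sum_a|G_{xa}|^2=\frac{\operatorname{Im}G_{xx}}\eta.\tag{2.1}$$
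Since $G_{aa}-G^{(x)}_{aa}=G_{ax}^2/G_{xx}$, we get
$$\sum_a|G_{aa}-G_{aa}^{(x)}|=\frac{\theta_x}\eta.\tag{2.2}$$
For any eigenpair $(\lambda,\mathbf w)$,
$$\operatorname{Im}G_{xx}\ge\frac{\eta w_x^2}{|\lambda-z|^2},\qquad \operatorname{Im}G_{xx}\ge\frac\eta{\alpha_x+|z|^2}\ge\frac\eta d.\tag{2.3}$$
The second bound follows from Jensen's inequality. Its last step holds with very high probability by Lemma A.1.

Let $m=m(E)$ be the Stieltjes transform of the semicircle law. Then $c\le|m|\le1$, $E+m=-1/m$ and $-E/m=\alpha(E)$.

### 2.2. Semilocalization

We import the following result. It collects Proposition 3.1, Definition 3.2, Lemmas 3.8 and 3.11 and Proposition 3.12 of [1], as combined in the proof of Theorem 3.4 there, with pruning parameter $1+\kappa/10$.

**Proposition 2.1 ([1]).** *With very high probability there is a symmetric matrix $\widehat H$ with $\|H-\widehat H\|\le d^{-1/3}$ such that:*

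- *the vectors $\mathbf v_\pm(x)$, $x\in\mathcal V$, are orthonormal eigenvectors of $\widehat H$ with eigenvalues $\pm\Lambda(\alpha_x)$;*
- *one further eigenvalue exceeds $\sqrt d/2$, and all others lie in $[-2-\kappa/4,2+\kappa/4]$;*
- *profiles of different vertices have disjoint supports, and $\mathbf v_\pm(x)_x\ge c$.*

We also use that $\|H-\mathbb EH\|\le C$ with high probability [1, Proposition 3.13]. Define
$$\mathcal W_E=\{x\in\mathcal V:|\Lambda(\alpha_x)-|E||\le\delta\},\qquad \mathcal U_E=\{x:\alpha(|E|-2\delta)\le\alpha_x\le d\}.$$
With very high probability, $\mathcal W_\lambda\subset\mathcal U_E$ whenever $|\lambda-E|\le\delta$. Chernoff's bound gives
$$\mathbb P(x\in\mathcal U_E)\prec N^{\rho(E)+\tau-1}.\tag{2.4}$$
Chernoff's bound and Lemma A.2, applied to $Y_x=\mathbb 1(2\le\alpha_x\le d)$ with $B=d^2+1$, show that
$$|\mathcal V|+|\mathcal U_E|+\#\{i:|\lambda_i|>2+\kappa/2\}\prec N^{1-c_*}.\tag{2.5}$$
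Here $\lambda_i$ are the eigenvalues of $H$, and the last term is at most $2|\mathcal V|+1$ by Proposition 2.1.

**Lemma 2.2.** *With very high probability, for all $2+\kappa/2\le|\lambda|\le2/\kappa$, $\mathcal R\subset\mathcal W_\lambda$ and $\mathbf u\in\mathbb R^N$,*
$$\Big\|\mathbf u-\sum_{x\in\mathcal R}\langle\mathbf u,\mathbf v(x)\rangle\mathbf v(x)\Big\|\le C\big(\|\mathbf u|_{\mathcal W_\lambda\setminus\mathcal R}\|+\|(H-\lambda)\mathbf u\|+d^{-1/3}\|\mathbf u\|\big).$$

*Proof.* The vectors $\mathbf v(x)$, $x\in\mathcal W_\lambda$, span the spectral subspace of $\widehat H$ for $[\lambda-\delta,\lambda+\delta]$. The component $\mathbf e$ of $\mathbf u$ orthogonal to it has norm at most $\delta^{-1}\|(\widehat H-\lambda)\mathbf u\|$. For $x\in\mathcal W_\lambda$ we have $u_x=\langle\mathbf u,\mathbf v(x)\rangle\mathbf v(x)_x+e_x$, which bounds the coefficients outside $\mathcal R$. ∎

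Taking $\mathcal R=\emptyset$, we see that an eigenvector has mass at least $c$ on $\mathcal W_\lambda$. Hence
$$F(z):=\sum_{|\lambda_i-E|\le\delta}\frac{\eta^2}{|\lambda_i-z|^2}\le C\eta\sum_{x\in\mathcal U_E}\operatorname{Im}G_{xx},\qquad F\le N\eta\Gamma\le F+CN\eta^2 .\tag{2.6}$$
By interlacing, $|F-F^{(x)}|\le2$.

### 2.3. Overview of proofs

Suppose that $\rho>1/2$ and that $\eta$ is slightly larger than $N^{-\rho}$. We show that
$$\operatorname{Im}\Sigma_x\succ\Gamma\succ N^{\rho-1}$$
for all vertices of degree at least $d/2$. This gives $w_x^2\le\eta/\operatorname{Im}\Sigma_x$, which is about $N^{1-2\rho}$.

The difficulty in the first inequality is that the average $\Gamma$ is dominated by very few vertices. We overcome it by a deterministic expansion argument in $\ell^p$, $p<2$. It adapts the proofs of restricted isometry for expanders in [8, 15]. In the bulk, a lower bound on $\operatorname{Im}\Sigma_x$ through the spreading of spectral mass is used, with a different proof, in [9].

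The second inequality needs a lower bound on the density of the discrete variable $\Sigma_x$. We show that the empirical law of the $G_{aa}$ solves the recursion of [6] approximately, using Chatterjee's method for mean-field equations [11]. Each iteration extends the decay of its Fourier transform to frequencies about $d$ times larger. The idea of drawing anticoncentration from the recursion comes from [4], where Kesten's inequality is used. Working in Fourier space gives two-sided Wegner estimates without loss in the exponent. We turn them into very high probability bounds by a size-bias argument in the spirit of [14].

For the upper bound on $\gamma$, we examine each vertex $x$ at the scale $\eta$ where $\eta|G_{xx}|$ slightly exceeds $w_x^2$. At that scale the number of such vertices is stable under deletion of one of them, so it can be estimated by its expectation.

## 3. Wegner estimates

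### 3.1. Statements

For $t\ge0$ define
$$\phi(t)=\frac1N\sum_ae^{itG_{aa}},\qquad \ell(t)=\frac1N\sum_ae^{-t\operatorname{Im}G_{aa}},\qquad R(z)=\frac1N\sum_{|\lambda_i|>2+\kappa/2}\frac1{|\lambda_i-z|}.$$
Note that $|\phi|\le\ell$ and that $\ell$ is decreasing.

**Definition 3.1.** A deterministic set of spectral parameters with $\eta\le N^{-\tau}$ is *regular* if, at each of its points, $R\le N^{-\tau}$ and $N\eta\Gamma\ge N^\tau$ with very high probability.

In this section $\epsilon\in(0,\tau/20)$ is an arbitrary constant.

**Definition 3.2.** The matrix $G^{(T)}(z)$ is *good* if the quantities $\Gamma,\phi,\ell$ computed from it satisfy:

- (G1) $N\eta\Gamma\ge N^\tau/2$.
- (G2) For some real $\bar m=m+o(1)$ and $\sigma^2\asymp1/d$, and all $t\le d^2$,
$$\phi(t)=e^{it\bar m}\big(1-\sigma^2t^2/2+O(t^3d^{-3/2}+N^{-c})\big).$$
- (G3) $|\phi(t)|\le e^{-c\min(t^2/d,1)}$ for $t\ge1$, and $|\phi(t)|\le d^{-1/3}$ for $t\ge d^2$.
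- (G4) $\ell(N^\epsilon/\Gamma)\le d^{-1/3}$.

**Proposition 3.3.** *If $z$ belongs to a regular set and $|T|=O(1)$, then $G^{(T)}(z)$ is good with very high probability.*

Now condition on a good $\mathcal G=G^{(T\cup\{x\})}(z)$. Let $d/2\le D\le d^2$, and let $a_1,\dots,a_D$ be independent and uniform in $[N]$. We write $\mathbf P,\mathbf E$ for such auxiliary randomness. Put
$$\Sigma=\frac1d\sum_{i,j}\mathcal G_{a_ia_j},\qquad \Sigma_0=\frac1d\sum_i\mathcal G_{a_ia_i},\qquad J(\omega)=\operatorname{Im}\frac{-1}{z+\omega+\Sigma_0}.$$
Call $(a_i)$ *admissible* if its entries are distinct and lie outside $T\cup\{x\}$. This has probability $1-o(1)$, also given an admissible $a_1$. Given $D^{(T)}_x=D$, the randomly ordered neighbours of $x$ have the law of $(a_i)$ conditioned to be admissible. So the next result applies to $\Sigma_x^{(T)}$.

**Proposition 3.4 (Wegner estimates).** *Let $\mathcal G$ be good, let $\eta\le N^{-\tau}$, and compute $\Gamma$ from $\mathcal G$.*

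1. *$\mathbf P(\operatorname{Im}\Sigma\le N^{-2\epsilon}\Gamma)\le N^{-\nu}$ for any fixed $\nu$.*
2. *$\mathbf P(|z+\Sigma|\le t\mid a_1)\le N^{2\epsilon}t$ for all $t\ge\Gamma$.*
3. *$\mathbf EJ(\omega)\le2d^3$ whenever $\operatorname{Im}\omega\ge0$. Moreover, there is $D=(\alpha(E)+o(1))d$ such that $\mathbf E[J(\omega)\mathbb 1_{\mathcal B^c}]\ge cd$ for real $\omega=O(1/d)$. Here $\mathcal B$ is any union of $O(d^2)$ events of probability $O(N^{-c})$, each involving at most two of the $a_i$.*
4. *For this $D$, $\mathbf E\big[\operatorname{Im}\frac{-1}{z+\Sigma}\,;\,(a_i)\text{ admissible}\big]\ge cd$.*

Proposition 3.3 rests on two lemmas, which we prove first.

### 3.2. Spreading of approximate eigenvectors

**Lemma 3.5.** *Fix $1<p<2$. The following holds with very high probability for all $2\le|z|\le2/\kappa$. Let $(u_a)_{a\in[N]}$ be vectors in a Hilbert space with $\|\sum_yH_{ay}u_y-zu_a\|\le e$ for all $a$. Let $U$ consist of the $k\le Nd^{-6}$ vertices with the largest $\|u_a\|$, and put $s=\min_U\|u_a\|$. Then*
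$$\Big(\sum_{a\in U}\|u_a\|^2\Big)^{1/2}\le d^3k^{1/p}(s+e).$$

*Proof.* We work on the event of Lemma A.1. Put $v=u\mathbb 1_U$ and $f=(H-z)v$. Then $f$ is supported on at most $kd^2$ vertices and $\|f_a\|\le e+ds$. Since $\|v\|_2\le\|v\|_p$, it suffices to prove $\|v\|_p\le\|f\|_p$.

For $U'\subset U$, let $D_a'$ be the number of neighbours of $a$ in $U'$. Let $S$ be the set of $a\notin U'$ with $D'_a\ge2$. Lemma A.1(c) for $U'\cup S$ gives
$$\#\{\text{edges in }U'\}+\sum_{a\in S}(D_a'-\tfrac32)\le\tfrac32|U'|+\log d .$$
As $D-1\le2(D-\frac32)$ for $D\ge2$, we obtain
$$\sum_a[D'_a-1]_+\le5|U'|\log d.\tag{3.1}$$

Order $U$ by decreasing $\|v_y\|$. For $a$ adjacent to $U$, let $\pi(a)$ be its first neighbour in $U$. Let $n_y$ be the number of $a\sim y$ with $\pi(a)\ne y$. The sum of $n_y$ over an initial segment $U'$ is the left side of (3.1). Summation by parts therefore yields $\sum_yn_y\|v_y\|^p\le5\log d\,\|v\|_p^p$.

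Write $(Av)_a=v_{\pi(a)}+r_a$. Hölder's inequality gives $\|r\|_p^p\le(d\log d)^{p-1}\sum_yn_y\|v_y\|^p$. Moreover, $\sum_a\|v_{\pi(a)}\|^p=\sum_y(D_y-n_y)\|v_y\|^p$. Using $Av=\sqrt d(zv+f)$ and $1-1/p<1/2$, we conclude that
$$\Big(\sum_yD_y\|v_y\|^p\Big)^{1/p}\le C\sqrt d\,\log d\,(\|f\|_p+\|v\|_p).$$
Since $p<2$, the restriction of $v$ to $\{D_y\ge d/2\}$ has $\ell^p$-norm $o(\|f\|_p+\|v\|_p)$.

On the remaining vertices we use $zv=Hv-f$. By Hölder's inequality and Lemma A.1(b), the restriction of $v$ to them has $\ell^p$-norm at most $\frac12\|f\|_p+d^{1/2-1/p}\log d\,\|v\|_p$. Adding the two bounds gives $\|v\|_p\le\|f\|_p$. ∎

Apply the lemma with $k=\lfloor Nd^{-6}\rfloor$, $u_a=\sqrt\eta\,G\mathbf 1_a$ and $e=\sqrt\eta$. Here $\|u_a\|^2=\operatorname{Im}G_{aa}$, and $\eta\le ds^2$ by (2.3). Thus $N\Gamma\le d^8N^{2/p}s^2$. Taking $p$ close to $2$, we find that with very high probability
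$$\#\{a:\operatorname{Im}G_{aa}\ge N^{-\epsilon/2}\Gamma\}\ge\lfloor Nd^{-6}\rfloor.\tag{3.2}$$

### 3.3. The self-consistent equation

Let $D$ be Poisson with mean $d$, let $a_1,a_2,\dots$ be independent and uniform, and put $X=\frac1d\sum_{i\le D}G_{a_ia_i}$.

**Lemma 3.6.** *Let $f$ be a deterministic $L$-Lipschitz function on the closed upper half-plane, with $L\ge1$, $|f|\le1$ and $f(\xi)=0$ for $|\xi|\ge4/\kappa$. Then*
$$\Big|\frac1N\sum_af(G_{aa})-\mathbf Ef\Big(\frac{-1}{z+X}\Big)\Big|\prec L\sqrt{\frac\Gamma{N\eta}}+\sqrt{\frac L{N\eta}} .$$

*Proof.* We may take $f$ real, and it suffices to prove the one-sided bound. Both $f$ and $f(-1/\cdot)$ are $L'$-Lipschitz with $L'=16L/\kappa^2$. Define
$$\Psi=\mathbf Ef\Big(\frac{-1}{z+X}\Big)+\min\Big(L'd\sqrt{\tfrac\Gamma{N\eta}},\,2\Big)+\frac{2d^2}N,\qquad Z=\frac1N\sum_xf(G_{xx})-\Psi .$$
Define $\Psi^{(x)}$ and $Z^{(x)}$ by replacing $G$ with $G^{(x)}$. By (2.2), both $|\Psi-\Psi^{(x)}|$ and $|Z-Z^{(x)}|$ are at most $\omega:=3L'd/(N\eta)$. We may assume $\omega\le1$.

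Let $\mathbb E_x$ denote expectation given $H^{(x)}$. By the Ward identity, the terms $a\ne a'$ of $\Sigma_x$ have $\mathbb E_x$-mean absolute value at most $d\sqrt{\Gamma^{(x)}/(N\eta)}$. The variables $A_{xa}$ can be coupled to independent Poisson variables outside an event of probability $d^2/N$. Hence $\mathbb E_xf(G_{xx})\le\Psi^{(x)}$, and so $\mathbb E_x[f(G_{xx})-\Psi]\le\omega$.

Replacing $Z$ by $Z^{(x)}$ in the $x$-th term below, we get for every fixed $k\ge1$
$$\mathbb EZ_+^{k+1}=\frac1N\sum_x\mathbb E\big[(f(G_{xx})-\Psi)Z_+^k\big]\le C_k\,\omega\,\mathbb E(Z_++\omega)^{k-1}.$$
By Hölder's inequality $\|Z_+\|_{L^{k+1}}\le C_k\sqrt\omega$, and Markov's inequality concludes the proof. ∎

### 3.4. Proof of Proposition 3.3

We first take $T=\emptyset$ and work on the event in Definition 3.1.

*Step 1: the recursion.* Let $\mathbf w_i$ be orthonormal eigenvectors and put
$$\beta_a=\sum_{|\lambda_i|\le2+\kappa/2}\frac{\mathbf w_i(a)^2}{\lambda_i-E}.$$
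Then $\beta_a$ is real, $|\beta_a|\le2/\kappa$, and
$$\Gamma\le\frac1N\sum_a|G_{aa}-\beta_a|\le R+C\eta\le CN^{-\tau}.$$
The global semicircle law holds with very high probability, by its version in expectation, interlacing and Azuma's inequality. So the average $\bar\beta$ of the $\beta_a$ is $m+o(1)$.

Put $Y=\frac1d\sum_{i\le D}\beta_{a_i}$. This compound Poisson variable has mean $\bar\beta$, variance of order $1/d$ and fourth central moment $O(d^{-2})$. Also $\mathbf E|X-Y|\le CN^{-\tau}$. By Chernoff's bound, outside an event of $\mathbf P$-probability $N^{-c}$,
$$|Y-m|\le1/8,\qquad |z+X+1/m|\le1/4.\tag{3.3}$$

Let $t_*=N^{\tau/4}/\Gamma\le N$. Apply Lemma 3.6 to $e^{it\xi}$ and $e^{-t\operatorname{Im}\xi}$, multiplied by a cutoff equal to one for $|\xi|\le3/\kappa$, for $t$ in a grid of mesh $N^{-3}$. The cutoff changes both sides by $O(N^{-c})$. Since $N\eta\Gamma\ge N^\tau$, we get for all $t\le t_*$
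$$\phi(t)=\mathbf Ee^{-it/(z+X)}+O(N^{-c}),\qquad \ell(t)\le\mathbf Ee^{-ct\operatorname{Im}X}+O(N^{-c}).\tag{3.4}$$

*Step 2: $t\le d^{7/5}$.* Let $\Phi:\mathbb R\to\mathbb R$ agree with $-1/(E+y)$ for $|y-m|\le1/4$ and satisfy $c\le\Phi'\le C$ and $|\Phi''|\le C$. Put $\psi(t)=\frac1N\sum_ae^{it\beta_a}$. For $t\le d^2$, the three functions $\phi(t)$, $\psi(t)$ and $\mathbf Ee^{it\Phi(Y)}$ agree up to $O(N^{-c})$.

The variable $\Phi(Y)$ has mean $\bar m=m+o(1)$, variance $\sigma^2\asymp1/d$ and third absolute central moment $O(d^{-3/2})$. This proves (G2). It follows that
$$|\phi(t)|,\,|\psi(t)|\le e^{-ct^2/d}\qquad(1/d\le t\le c_1\sqrt d).\tag{3.5}$$
Since $\beta$ is bounded, $1-|\psi(\kappa/4)|^2\ge c\operatorname{Var}\beta$. So (G2) also gives $\operatorname{Var}\beta\le C/d$.

For $c_1\sqrt d\le t\le c_2d$ we linearize $\Phi$ at $\bar\beta$. With $s=t\Phi'(\bar\beta)$,
$$|\mathbf Ee^{it\Phi(Y)}|\le\exp\Big(-\frac dN\sum_a\big(1-\cos(s\beta_a/d)\big)\Big)+\frac{Ct}d\le e^{-ct^2/d}+Cc_2 .$$
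This is at most $1-c$ if $c_2$ is small enough.

For $c_2d\le t\le d^{7/5}$ we condition on $D\in[d/2,2d]$ and linearize at $D\bar\beta/d$. The conditional variance of $Y$ is $O(d^{-2})$. By (3.5), for some $s\asymp t$,
$$|\mathbf E[e^{it\Phi(Y)}\mid D]|\le|\psi(s/d)|^D+Ct/d^2\le e^{-ct^2/d^2}+Cd^{-3/5}.$$
So the first bound of (G3) holds for $t\le d^{7/5}$, and $|\phi(t)|\le d^{-1/2}$ for $d^{6/5}\le t\le d^{7/5}$.

*Step 3: $d^{7/5}\le t\le t_*$.* Let $\chi$ be a smooth cutoff equal to one for $|u+1/m|\le1/2$ and supported in $|u+1/m|\le3/4$. Write $\chi(u)e^{-it/u}=\int k(s)e^{isu}\,ds$. Then $|k|\le C$. Two integrations by parts give $|k(s)|\le C(t+|s|)^{-2}$ for $s\notin[t/C_0,C_0t]$, if $C_0$ is large.

The function
$$Q(\zeta)=e^{-it/\zeta}-\int_{t/C_0}^{C_0t}k(s)e^{is\zeta}\,ds$$
is bounded and holomorphic in the upper half-plane. Its boundary values are $(1-\chi(u))e^{-it/u}+O(1/t)$. By the Poisson formula, $|Q|\le C$ everywhere, and $|Q(\zeta)|\le C/t+C\operatorname{Im}\zeta$ if $|\zeta+1/m|\le1/4$.

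Insert $\zeta=z+X$, restrict to $D\ge d/2$, and use (3.3), (3.4) and $\mathbf E\operatorname{Im}X=\Gamma$. This gives
$$|\phi(t)|\le Ct\sup_{t/C_0\le s\le C_0t}|\phi(s/d)|^{d/2}+C/t+O(N^{-c}).$$
For $t\le d^{9/4}$ the supremum is at most $e^{-cd^{4/5}}$ by Step 2. For larger $t$ we have $d^{6/5}\le s/d\le t/2$, so by induction the supremum is at most $d^{-d/4}\le N^{-3}$. Thus $|\phi(t)|\le d^{-1/2}$ up to $t_*$.

*Step 4: $t\ge t_*$.* Put $q=1-\ell$. By (3.2), $q(t_0)\ge d^{-7}$ for $t_0=N^{\epsilon/2}/\Gamma$. The second relation in (3.4) says that
$$q(t)\ge1-e^{-dq(ct/d)}-O(N^{-c}).$$
Seven iterations give $q((d/c)^7t_0)\ge3^{-7}$. One more gives $\ell(N^\epsilon/(2\Gamma))\le N^{-c}$. This proves (G4), and also (G3) for $t\ge t_*$.

Finally, let $|T|=O(1)$. By (2.2), $\Gamma^{(T)}=\Gamma(1+O(N^{-\tau}))$. For $t\le t_*$, deleting $T$ changes $\phi(t)$ and $\ell(t)$ by at most $|T|t/(N\eta)=O(N^{-c})$. For $t\ge t_*$ we use $|\phi^{(T)}(t)|\le\ell^{(T)}(t_*)$. Hence $G^{(T)}$ is good. ∎

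### 3.5. Proof of Proposition 3.4

We use repeatedly that $(o(1))^d$ is smaller than any power of $1/N$, and that
$$\mathbf E|\mathcal G_{a_1a_2}|^2=\frac\Gamma{N\eta}\le2N^{-\tau}\Gamma^2.\tag{3.6}$$

*Part 1.* Put $s=N^\epsilon/\Gamma$. Let $(g_a)$ be a centred Gaussian vector with covariance $2s\operatorname{Im}\mathcal G$, and let $Q=\frac1N\sum_ae^{ig_a}$. Then
$$\mathbf Ee^{-sd\operatorname{Im}\Sigma}=\mathbf EQ^D,\qquad \mathbf EQ=\ell(s)\le d^{-1/3}.$$
Since $\|\operatorname{Im}\mathcal G\|\le1/\eta$, the variable $Q$ is a Lipschitz function of a standard Gaussian vector, with constant $\sqrt{2s/(N\eta)}\le N^{-\tau/4}$. By Gaussian concentration, $|Q|\le2d^{-1/3}$ outside an event of probability $e^{-N^c}$. So $\mathbf E|Q|^D\le N^{-\nu-1}$, and Markov's inequality applies.

*Part 2.* Put $t'=N^\epsilon t$. Call an index $i$ *heavy* if $\operatorname{Im}\mathcal G_{a_ia_i}>t'$, and a pair $i\ne j$ *close* if $|\mathcal G_{a_ia_j}|>t$. These events have probability at most $N^{-\epsilon}$ and $2N^{-\tau}$ respectively.

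Let $k=\lceil3/\epsilon\rceil$. Outside an event of probability $N^{-2}$, the set $\{2,\dots,D\}$ contains fewer than $k$ heavy indices and fewer than $k$ disjoint close pairs. In that case there is $K\ni1$ with $|K|\le3k$ whose complement contains no heavy index and no close pair. We fix $K$, at the price of a factor $d^C$.

Let $u_a=\sqrt\eta\,\mathcal G\mathbf 1_a$, so that $\|\sum_iu_{a_i}\|^2=d\operatorname{Im}\Sigma$. If $|z+\Sigma|\le t$, the triangle inequality gives $\|\sum_{i\in K}u_{a_i}\|\le2d^2\sqrt{t'}$. By (G1), the vector $f_a=\sum_{i\in K}\mathcal G_{aa_i}$ then satisfies
$$\frac1N\sum_a|f_a|^2\le\frac{4d^4t'}{N\eta}\le N^{-\tau/2}t'^2 .$$

Condition on values $(a_i)_{i\in K}$ for which this bound holds, and put $\xi_a=\operatorname{Re}(\mathcal G_{aa}+2f_a)$. The off-diagonal terms of $\Sigma$ with both indices outside $K$ contribute at most $d^3t$. So on our event, $S=\sum_{i\notin K}\xi_{a_i}$ lies within $l=dt'$ of a given point.

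For $0\le s\le1/l$,
$$\Big|\frac1N\sum_ae^{is\xi_a}-\phi(s)\Big|\le s(\Gamma+2N^{-\tau/4}t')\le N^{-c}.$$
By (G3), $|\mathbf Ee^{isS}|\le N^{-2}$ for $d^2\le s\le1/l$. Esseen's inequality [13],
$$\sup_y\mathbf P(|S-y|\le l)\le Cl\int_0^{1/l}|\mathbf Ee^{isS}|\,ds,$$
bounds the probability by $Cd^3t'+CN^{-2}$. Since $t\ge\Gamma\ge1/N$, the claim follows.

*Part 3.* We have
$$\mathbf EJ(\omega)=d\operatorname{Re}\int_0^\infty e^{idt(z+\omega)}\phi(t)^D\,dt.$$
By (G3), the range $t\ge d^2$ contributes at most $d^{-D/3}/\eta=o(1)$. This gives the upper bound.

Now let $D$ be the integer nearest to $-dE/\bar m$, and let $\omega=O(1/d)$ be real. By (G3), the range $t\ge d^{1/100}$ contributes $o(1)$. On the remaining range we use (G2). With $y=d(E+\omega)+D\bar m=O(1)$ and $v=D\sigma^2\asymp1$, we get
$$\frac1d\mathbf EJ(\omega)=\int_0^\infty\cos(yt)e^{-vt^2/2}\,dt+o(1)=\sqrt{\frac\pi{2v}}\,e^{-y^2/(2v)}+o(1)\ge c.$$
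For each event composing $\mathcal B$, condition on the variables it involves and apply the upper bound to the others. This gives $\mathbf E[J(\omega)\mathbb 1_{\mathcal B}]\le Cd^5N^{-c}$.

*Part 4.* Let $\mathcal B$ be the event that $(a_i)$ is not admissible or that $|\mathcal G_{a_ia_j}|>N^{-\tau/4}\Gamma$ for some $i\ne j$. By (3.6), part 3 applies to it. The event $\operatorname{Im}\Sigma_0\le N^{-\epsilon}\Gamma/d$ has probability at most $e\,\ell(N^\epsilon/\Gamma)^D\le N^{-2}$, and $J(0)\le N$. Outside these two events $|\Sigma-\Sigma_0|\le\frac12\operatorname{Im}\Sigma_0$, which implies $\operatorname{Im}\frac{-1}{z+\Sigma}\ge J(0)/5$. ∎

## 4. The localization exponent

Abbreviate $\rho=\rho(E)$ and $\bar\rho=\max(\rho,1/2)$, so that $\gamma_*=2\bar\rho-1$. Define
$$\eta_0=N^{-\bar\rho+4\tau},\qquad \mathbf S=\{E+i\eta:E\in\mathcal E,\ \eta_0\le\eta\le N^{-\tau}\}.$$

### 4.1. The density of states and proof of Theorem 1.2

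**Proposition 4.1.** *The set $\mathbf S$ is regular. For $z\in\mathbf S$,*
$$\eta N^\rho\prec1+F,\qquad F\prec\eta\sum_{x\in\mathcal U_E}|G_{xx}|\prec1+\eta N^{\rho+\tau},\tag{4.1}$$
$$|G_{xx}|\,\mathbb 1(D_x\ge d/2)\prec1/\Gamma.\tag{4.2}$$

*Proof.* We first prove the estimates on any regular set. The bound (4.2) follows from Proposition 3.3 and part 1 of Proposition 3.4.

Parts 1 and 2 of Proposition 3.4 give
$$\mathbf E|z+\Sigma|^{-1}=\int_\eta^\infty\mathbf P(|z+\Sigma|\le t)\,t^{-2}\,dt\le N^{5\epsilon}.$$
With (2.4), Lemma A.2 applies to $Y_x=\eta|G_{xx}|\mathbb 1(x\in\mathcal U_E)$ with $M=\eta N^{\rho+\tau}$ and $B=d^2+1$. Indeed, deleting $x\in\mathcal U_E$ removes at most $d^2+1$ vertices from $\mathcal U_E$, and (2.2) controls the remaining terms. Together with (2.6), this proves the upper bounds in (4.1).

For the lower bound we may assume $M:=\eta N^{\rho-\epsilon}\ge1$. Write $F=\sum_xF_x$, where
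$$F_x=\sum_{|\lambda_i-E|\le\delta}\frac{\eta^2\mathbf w_i(x)^2}{|\lambda_i-z|^2}\ge\big[\eta\operatorname{Im}G_{xx}-C\eta^2\big]_+ .$$
The degree $D$ in part 4 of Proposition 3.4 has probability $N^{\rho-1+o(1)}$. Hence $\mathbb E_xF_x\ge M/N$ whenever $G^{(x)}$ is good. Since $1+F$ and $1+F^{(x)}$ agree up to a factor $3$, for any fixed $n$ and $\nu$ we get
$$\mathbb E(1+F)^{1-n}\ge\sum_x\mathbb E\frac{F_x}{(1+F)^n}\ge9^{-n}M\big(\mathbb E(1+F)^{-n}-N^{-\nu}\big).$$
By induction $\mathbb E(1+F)^{-n}\le C_nM^{-n}$, which proves the lower bound.

It remains to prove regularity. Let $\eta_1=N^{-c_*/4}$ and $\mathbf S_j=\{z\in\mathbf S:\eta\ge\eta_1N^{-j\tau}\}$. The set $\mathbf S_0$ is regular by (2.3) and (2.5).

Suppose that $\mathbf S_j$ is regular, and let $z\in\mathbf S_j$ with $\eta\le\eta_1$. Then $N\eta\Gamma\ge N^{3\tau}$ with very high probability. This follows from (4.1) if $\rho\ge1/2$, and from (2.3) otherwise.

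By (2.5), (2.6) and (4.2) we have $\Gamma\prec\eta+N^{-c_*}/\Gamma$, so $\Gamma\prec N^{-c_*/4}$. A dyadic decomposition of $|\lambda_i-z|$ gives
$$R(z)\prec\frac{N^{-c_*}}{\eta_1}+\sum_{k\ge0:\,2^k\eta\le\eta_1}\Gamma(E+i2^k\eta)\prec N^{-c_*/4}.$$
Decreasing $\eta$ by a factor of at most $N^\tau$ increases $R$ by at most $N^\tau$, and decreases $\eta\Gamma$ by at most $N^{2\tau}$. So $\mathbf S_{j+1}$ is regular. After $O(1)$ steps we reach $\mathbf S$. ∎

*Proof of Theorem 1.2.* Take $\tau<\varepsilon/10$, and let $n$ be the number of eigenvalues in question. Then
$$F(E+i\eta N^{-2\tau})-2N^{-4\tau}F(E+i\eta)\le n\le2F(E+i\eta),$$
and (4.1) gives both bounds. ∎

### 4.2. Concentration of mass and proof of Theorem 1.1

**Proposition 4.2.** *Let $E\in\mathcal E$. With very high probability, every eigenvector with eigenvalue $|\lambda-E|\le2\eta_0$ satisfies*
$$\sum_{x\in\mathcal U_E}w_x^2\,\mathbb 1\big(w_x^2\le N^{-\gamma_*(E)-14\tau}\big)\le N^{-\tau/2}.$$

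We first deduce the main theorem.

*Proof of Theorem 1.1.* Take $\tau$ small compared with $\varepsilon$, and approximate $\lambda$ by a point $E$ of a grid of mesh $N^{-2}$. Let
$$\mathcal R=\{x\in\mathcal W_\lambda:w_x^2>N^{-\gamma_*(E)-14\tau}\}.$$
Lemma 2.2 and Proposition 4.2 give part 2, as well as $\sum_{x\in\mathcal R}w_x^2\ge c$. This implies the upper bound on $\gamma(\mathbf w)$ and the lower bound in part 3 for $p\ge2$.

The lower bound on $\gamma(\mathbf w)$ is trivial if $\rho\le1/2$. Otherwise, (2.6) and (4.1) give $\Gamma(E+i\eta_0)\succ N^{\rho-1}$. For $D_x\ge d/2$, (2.3) and (4.2) then yield
$$w_x^2\le2\eta_0\operatorname{Im}G_{xx}(E+i\eta_0)\prec N^{1-2\rho+4\tau}.$$
Suppose that $|w_x|$ is maximal at a vertex of degree less than $d/2$. The eigenvalue equation there and Lemma A.1(b) give
$$2\|\mathbf w\|_\infty\le d^{-1/2}\log d\,\|\mathbf w\|_\infty+\sqrt d\max_{D_y\ge d/2}|w_y|.$$
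This proves part 1, and by interpolation the upper bound in part 3 for $p\ge2$.

For $p<2$ the upper bound is Hölder's inequality. For the lower bound, Lemma 3.5 with $e=0$ shows that at least $\lfloor Nd^{-6}\rfloor$ entries satisfy $|w_x|\ge N^{-1/2-\varepsilon}$. ∎

Proposition 4.2 rests on the following count.

**Lemma 4.3.** *Let $z\in\mathbf S$. Let $u,v>0$ be deterministic, with $v\le4u$, $1/u\ge\eta+N^{\bar\rho+\tau-1}$ and $v/u^2\ge N^\tau\eta$. Then*
$$\#\{x\in\mathcal U_E:u\le|G_{xx}|\le4u,\ v\le\operatorname{Im}G_{xx}\le2v\}\prec N^{\gamma_*+2\tau}\,\frac uv+\frac1{u\eta}.$$

*Proof.* Choose a $(C/v)$-Lipschitz function $\chi$ with values in $[0,1]$ that equals one on the region in question. We may arrange that $\chi(\xi)$ vanishes unless $u/2\le|\xi|\le5u$ and $v/2\le\operatorname{Im}\xi\le3v$. We apply Lemma A.2 to $Y_x=\chi(G_{xx})\mathbb 1(x\in\mathcal U_E)$.

If $Y_x\ne0$, then $\theta_x\le6v/u$. By (2.2), the first hypothesis of Lemma A.2 holds with $B=C/(u\eta)+d^2+1$. Note that $1/(u\eta)\ge1$.

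For the second hypothesis, let $\mathcal G$ be the Green function with $T\cup\{x\}$ deleted. If $Y_x\neq0$, then $|z+\Sigma|\le2/u$ and $\operatorname{Im}\Sigma\ge v/(100u^2)$. As $\operatorname{Im}\mathcal G$ is positive semidefinite, some neighbour $a_i$ satisfies
$$\operatorname{Im}\mathcal G_{a_ia_i}\ge\frac v{100d^3u^2}\gg\eta.$$
Eigenvalues farther than $\delta$ from $E$ contribute at most $\eta/\delta^2$ to each diagonal entry of $\operatorname{Im}\mathcal G$. So (4.1) gives
$$\frac1N\sum_a\big[\operatorname{Im}\mathcal G_{aa}-\eta/\delta^2\big]_+\le\frac{F+C}{N\eta}\prec N^{\bar\rho+\tau-1}.$$
Hence a given neighbour has this property with probability $\prec N^{\bar\rho+\tau-1}u^2/v$.

Moreover $\Gamma\prec1/u$. Conditionally on that neighbour, part 2 of Proposition 3.4 bounds the probability of $|z+\Sigma|\le2/u$ by $\prec1/u$. With (2.4), the second hypothesis holds with $M=N^{2\bar\rho-1+2\tau}u/v$. ∎

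*Proof of Proposition 4.2.* Put $K=N^{6\tau}$. For dyadic $\mu\in[N^{-2},N^{-\gamma_*-14\tau}]$ let
$$S_\mu=\{x\in\mathcal U_E:\mu/2<w_x^2\le\mu\}.$$
Smaller entries are negligible, so it suffices to prove $\mu|S_\mu|\prec N^{-\tau}$.

For $x\in S_\mu$, let $\eta$ be the smallest number of the form $2^j\eta_0$, $j\ge0$, with $\eta|G_{xx}(E+i\eta)|\ge K\mu$. By (2.3) it exists and is at most $N^{-\tau}$.

By (4.1), the number of $x$ with $j=0$ is $\prec\eta_0N^{\bar\rho+\tau}/(K\mu)=N^{-\tau}/\mu$.

Suppose that $j\ge1$, and put $u=K\mu/\eta$. Since $|\partial_\eta\log G_{xx}|\le1/\eta$, minimality of $\eta$ gives $u\le|G_{xx}|\le4u$. By (2.3), $\operatorname{Im}G_{xx}\ge u/(10K)$. So $v\le\operatorname{Im}G_{xx}\le2v$ for some dyadic multiple $v\le 4u$ of $u/(10K)$. The hypotheses of Lemma 4.3 hold, because
$$\frac1u\ge\eta N^{\gamma_*+8\tau}\ge\eta+N^{\bar\rho+\tau-1},\qquad \frac v{u^2}\ge\frac\eta{10K^2\mu}\ge N^\tau\eta .$$
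There are $O(d^3)$ deterministic choices of $(\mu,\eta,v)$. Hence the number of such $x$ is $\prec N^{\gamma_*+8\tau}+1/(K\mu)\prec N^{-6\tau}/\mu$. ∎

## 5. Localization around a single vertex

In this section $\eta=N^{-1/2+4\tau}$, and $\tau$ is small depending on $\rho_0$. For $E\in\mathcal E$ with $|E|\ge E_0$, (2.6) and (4.1) give $F\prec1$ and $\Gamma\prec\eta$ at $z=E+i\eta$.

### 5.1. Proof of Theorem 1.3, part 1

Put $t=N^{15\tau}\eta$. Call $E$ *doubly resonant* if two distinct $x,y\in\mathcal U_E$ satisfy $|G_{xx}|,|G_{yy}|\ge1/t$.

**Lemma 5.1.** *If $E\in\mathcal E$ and $|E|\ge E_0$, then $E$ is doubly resonant with probability $\prec N^{2\rho_0+2\tau}t^2$.*

*Proof.* Adjacent pairs contribute $\prec N^{2\rho_0+2\tau}d/N$. So let $x\not\sim y$. By Schur's formula,
$$G_{xx}=\frac{-V_y}{V_xV_y-V_{xy}^2},\qquad V_y=\frac{-1}{G^{(x)}_{yy}},\quad V_x=\frac{-1}{G^{(y)}_{xx}},\quad V_{xy}=\frac1d\sum_{a\sim x,\,a'\sim y}G^{(xy)}_{aa'} .$$
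By symmetry we may assume $|V_y|\le|V_x|$. Then $|G_{xx}|\ge1/t$ implies $|V_y|^2\le t|V_y|+|V_{xy}|^2$, and so $|V_y|\le t+|V_{xy}|$.

Order the neighbours $(a_i)$ of $x$ and $(a'_j)$ of $y$ at random. At the price of a factor $d^4$, it suffices to consider the event
$$|G_{xx}|\ge1/t,\qquad |V_y|\le t+d^3|G^{(xy)}_{a_1a_1'}| .$$
We apply part 2 of Proposition 3.4 twice. Given $H^{(x)}$ and $a_1$, the first condition has probability $\prec t$. Given $H^{(xy)}$, $a_1$ and $a_1'$, the second has probability $\prec t+|G^{(xy)}_{a_1a'_1}|$. By (3.6), the last term has mean $\prec N^{-1/2}$ over $a_1,a_1'$. We conclude using (2.4) and summing over $x,y$. ∎

Take a grid of mesh $\eta$ in $\{E_0\le|E|\le1/\kappa\}$. Each grid point has $\prec1$ eigenvalues within distance $\eta$. By Lemma 5.1 and Markov's inequality, with high probability at most $N^{2\rho_0-1/2+37\tau}$ eigenvalues lie within $\eta$ of a doubly resonant grid point. These are the exceptions.

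Any other eigenvalue $\lambda$ lies within $\eta$ of a grid point $E$ that is not doubly resonant. Consider any eigenvector with eigenvalue within $2\eta$ of $E$. By (2.3), $w_x^2>N^{-14\tau}$ implies $|G_{xx}|\ge1/t$, and at most one $x\in\mathcal U_E$ has the latter property. Proposition 4.2 and Lemma 2.2 give
$$\|\mathbf w|_{\mathcal U_E\setminus\{x\}}\|^2\le N^{-\tau/2},\qquad \langle\mathbf w,\mathbf v(x)\rangle^2=1-o(1).$$
The vertex $x$ depends only on $E$, so by orthogonality there is only one such eigenvector. Thus
$$\lambda\text{ is simple and at distance at least }N^{-1/2+4\tau}\text{ from the rest of the spectrum.}\tag{5.1}$$

To prove the decay, let $M_r=\|\mathbf w|_{B_r(x)^c}\|^2$ and $\mathbf u=\mathbf w\mathbb 1_{B_r(x)^c}$, with $1\le r\le\frac{\log N}{2\log d}$. The vector $(H-\lambda)\mathbf u$ involves only the block of $H$ between the spheres of radii $r$ and $r+1$. This block has norm $O(1)$, because $\|H-\mathbb EH\|\le C$ and $|B_{r+1}(x)|\le N^{2/3}$. Lemma 2.2 with $\mathcal R=\emptyset$ yields
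$$M_{r+1}\le M_r\le CN^{-\tau/2}+C(M_{r-1}-M_{r+1}).$$
Hence $M_r\le Ce^{-cr}$ in this range. By monotonicity the bound extends to $r\le\log N/\log d$ with a smaller $c$. ∎

### 5.2. Proof of Theorem 1.3, part 2

Decreasing $\kappa$, we may assume that $E_0$ is an interior point of $\mathcal E$. Let $c_0>0$ be a small constant. Say that the graph is *unsplit* if there is no $x\in\mathcal V$ at which two eigenvectors, with distinct eigenvalues within $2N^{-\tau}$ of $E_0$, both satisfy $w_x^2\ge c_0$.

If the graph is not unsplit, Lemma 2.2 with $\mathcal R=\mathcal W_\lambda$ shows that both eigenvectors satisfy $\langle\mathbf w,\mathbf v(x)\rangle^2\ge c_0/2$. The claim then follows from Bessel's inequality. So we must show that the graph is unsplit with probability $o(1)$.

The matrix $H^{(x)}$ is the same model on $N-1$ vertices, up to a factor $1+O(1/N)$. All previous results therefore apply to it, and it suffices to prove the claim for $H^{(x)}$.

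*Step 1: the environment.* We use Theorem 1.2, part 1 of Theorem 1.3, and (5.1) with $10\tau$ in place of $\tau$. With high probability, $H^{(x)}$ has at least $N^{\rho_0-2\tau}$ eigenvalues $\lambda\in[E_0,E_0+N^{-\tau}]$ that are simple, have a localized eigenvector $\mathbf w$, and are at distance at least $N^{-1/2+40\tau}$ from the rest of the spectrum.

Fix one of them. Let $(\lambda_k,\mathbf w_k)$ run over the other eigenpairs of $H^{(x)}$ with $|\lambda_k-\lambda|\le\delta/2$. Let $\mathcal G^{\rm far}(\zeta)$ be the contribution to $G^{(x)}(\zeta)$ of the eigenvalues farther than $\delta/2$ from $\lambda$. Put
$$B=\mathcal G^{\rm far}(\lambda),\qquad q_a=\sum_k\frac{\mathbf w_k(a)^2}{|\lambda_k-\lambda|}.$$
By (4.1) and a dyadic decomposition, $\sum_aq_a\prec N^{1/2-40\tau}$. So $q_a\le N^{-1/2}$ for all but $N^{1-39\tau}$ vertices.

Call $a$ *ordinary* if $q_a\le N^{-1/2}$ and $|w_a|\le N^{-1/2+\tau}$. Call it *strong* if $q_a\le N^{-1/2}$ and $N^{3\tau}\eta\le|w_a|\le N^{5\tau}\eta$. All but a fraction $2N^{-2\tau}$ of the vertices are ordinary.

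By Lemma 3.5 with $k=\lceil N^{1-16\tau}\rceil$, at least $k$ entries of $\mathbf w$ exceed $N^{3\tau}\eta$ in absolute value. At most $N^{1-18\tau}$ entries exceed $N^{5\tau}\eta$. So there are at least $N^{1-17\tau}$ strong vertices.

Let $z=E+i\eta$, where $E$ is the point nearest to $\lambda$ in a grid of mesh $N^{-2}$. We may assume that $\mathcal G=G^{(x)}(z)$ is good. For ordinary $a$ we have $\mathcal G_{aa}=B_{aa}+O(\eta)$. Let $\Xi_x$ be the event, determined by $H^{(x)}$ and of high probability, on which all statements of this step hold.

*Step 2: creating a resonance.* Let $D$ be as in part 3 of Proposition 3.4. Let $\Omega_\lambda$ be the event that the neighbours of $x$ can be listed as $a_0,a_1,\dots,a_D$ in such a way that:

- $a_0$ is strong and $a_1,\dots,a_D$ are ordinary;
- $|B_{a_ia_j}|\le\eta$ for all $i\ne j$;
- $V:=z+\omega+\Sigma_0$ satisfies $|V|\le N^\tau\eta$, where $\omega=B_{a_0a_0}/d$.

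Fix a strong $a_0$. Let $\mathcal B$ be the event that admissibility of $(a_0,\dots,a_D)$ or one of the first two conditions fails. Since $\|B\|\le C$, part 3 of Proposition 3.4 applies and gives $\mathbf E[J(\omega)\mathbb 1_{\mathcal B^c}]\ge cd$.

Outside $\mathcal B$ we have $\operatorname{Im}V\le C\eta$. If moreover $|V|>N^\tau\eta$, then $J(\omega)\le CN^{-\tau}J(\omega+iN^\tau\eta)$, whose expectation is $o(1)$. As $J(\omega)\le1/\eta$, all three conditions hold with probability at least $\eta$. Therefore
$$\mathbb P(\Omega_\lambda\mid H^{(x)})\ge N^{\rho_0-1-17\tau-o(1)}\,\eta.\tag{5.2}$$

On $\Omega_\lambda$, put $\mathbf s=d^{-1/2}\sum_{i=0}^D\mathbf 1_{a_i}$ and $U(\zeta)=\zeta+\langle\mathbf s,\mathcal G^{\rm far}(\zeta)\mathbf s\rangle$. Then $|U(\lambda)|\le2N^\tau\eta$ and $Z:=U'(\lambda)\in[1,C]$. The number $s=|\langle\mathbf s,\mathbf w\rangle|/\sqrt Z$ lies in $[N^{2\tau}\eta,N^{5\tau}\eta]$.

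For $\operatorname{Im}\zeta\ge\eta$ we have $|\lambda_k-\lambda|\le2|\lambda_k-\zeta||\zeta-\lambda|/\eta$. Hence
$$\sum_k\frac{\langle\mathbf s,\mathbf w_k\rangle^2}{|\lambda_k-\zeta|}\le\frac{C|\zeta-\lambda|}\eta\sum_iq_{a_i}\le N^{-\tau}|\zeta-\lambda|.$$
If also $|\zeta-\lambda|\le3N^{-\tau}$, then (2.1) gives
$$\frac{-1}{G_{xx}(\zeta)}=Z\Big(\zeta-\lambda-\frac{s^2}{\zeta-\lambda}\Big)+O\big(N^\tau\eta+N^{-\tau}|\zeta-\lambda|\big).$$
We draw two consequences:

- (a) At $\zeta_\pm=\lambda\pm s+is/d$ we have $G_{xx}(\zeta_\pm)\operatorname{Im}\zeta_\pm=i/(2Z)+o(1)$.
- (b) If $\eta\le\operatorname{Im}\zeta\le N^{5\tau}\eta$ and $N^{6\tau}\eta\le|\zeta-\lambda|\le3N^{-\tau}$, then $\theta_x(\zeta)=O(N^{-\tau})$.

In particular, the events $\Omega_\lambda$ for different $\lambda$ are disjoint.

*Step 3: counting pivotal vertices.* Call $x$ *pivotal* if $\Xi_x$ holds, $H^{(x)}$ is unsplit, and $\Omega_\lambda$ holds for some $\lambda=\lambda(x)$. Summing (5.2) over $\lambda$ and $x$, we get
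$$\mathbb E\,\#\{\text{pivotal vertices}\}\ge N^{2\rho_0-1/2-16\tau}\big(\mathbb P(H^{(1)}\text{ is unsplit})-o(1)\big).\tag{5.3}$$

Suppose that $x$ and $x'$ are pivotal and $|\lambda(x)-\lambda(x')|\ge2N^{6\tau}\eta$. Let $\lambda,s,Z,\zeta_\pm$ be those of $x$. By (2.2), property (a) for $x$ and property (b) for $x'$,
$$\operatorname{Im}\zeta_\pm\cdot\operatorname{Im}G^{(x')}_{xx}(\zeta_\pm)\ge\frac1{3Z}.$$
Eigenvalues farther than $s/2$ from $\lambda\pm s$ contribute $O(d^{-2})$ to the left side. By interlacing, $H^{(x')}$ has at most three eigenvalues in $[\lambda-2s,\lambda+2s]$. So for each sign it has an eigenvector with eigenvalue within $s/2$ of $\lambda\pm s$ and mass at least $1/(10Z)$ at $x$. For small $c_0$, this contradicts the assumption that $H^{(x')}$ is unsplit.

Hence all the intervals $[\lambda(x)-2s,\lambda(x)+2s]$, with $x$ pivotal, lie in one interval $I$ of length $5N^{6\tau}\eta$. By (a), the spectral measure of $H$ at each pivotal vertex gives mass at least $c$ to $I$. The sum of these masses is at most the number of eigenvalues in $I$, which is $\prec1$ by (4.1).

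So the left side of (5.3) is at most $N^\tau$. Since $\rho_0>1/4$, taking $\tau$ small gives $\mathbb P(H^{(1)}\text{ is unsplit})\to0$. ∎

## Appendix A. Auxiliary estimates

**Lemma A.1.** *The following hold with very high probability.*

- *(a) All degrees are at most $d\log d$.*
- *(b) Every vertex has at most $\log d$ neighbours of degree less than $d/2$.*
- *(c) Every set of $s\le Nd^{-4}$ vertices spans at most $\frac32s+\log d$ edges.*

*Proof.* Part (a) is Chernoff's bound. With $l=\lceil\log d\rceil$, a union bound and Chernoff's bound show that (b) fails with probability at most $Nd^le^{-ld/10}$. For (c), put $k=\lceil\frac32s+\log d\rceil$. The probability that some set of size $s$ spans $k$ edges is at most
$$\binom Ns\binom{\binom s2}k\Big(\frac dN\Big)^k\le\Big(\frac{eN}s\Big)^s\Big(\frac{sd}N\Big)^k\le2^{-s}\Big(\frac{sd}N\Big)^{\log d}.$$
The sum over $s$ is at most $(Cd\log d/N)^{\log d}$. ∎

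**Lemma A.2.** *Let $M\ge N^{-1}$ and $B\ge1$ be deterministic. For $x\notin T$, let $Y_x^{(T)}\in[0,1]$ be a function of $H^{(T)}$, and put $Y^{(T)}=\sum_{x\notin T}Y^{(T)}_x$. Suppose that, uniformly over $x$ and over sets $T$ of any fixed size,*

1. *$Y^{(T)}\le Y^{(T\cup\{x\})}+B$ whenever $Y^{(T)}_x\ne0$;*
2. *$\mathbb E[Y_x^{(T)}\mid H^{(T\cup\{x\})}]\prec M/N$.*

*Then $Y^{(\emptyset)}\prec M+B$.*

*Proof.* For fixed $n$ and $\epsilon$,
$$\mathbb E(Y^{(T)})^n\le\sum_x\mathbb E\big[Y_x^{(T)}(Y^{(T\cup\{x\})}+B)^{n-1}\big]\le N^\epsilon M\max_x\mathbb E(Y^{(T\cup\{x\})}+B)^{n-1}+1 .$$
By induction on $n$, $\mathbb E(Y^{(T)})^n\le C_n(N^\epsilon M+B)^n$. Markov's inequality concludes the proof. ∎
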